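\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Resolution of Einstein orbifolds by arbitrary bubble trees}
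\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a compact Einstein orbifold is a noncollapsing limit of smooth Einstein manifolds with bounded energy. We prove an identity between its curvature at each singular point and the renormalized volume and asymptotic Weyl tensor of the outermost bubble there. The identity holds in every dimension $m\ge4$, for every Einstein constant and for every bubble tree. Yao obtained it for negative Einstein constant and a smooth bubble.

It follows that no singular spherical or hyperbolic orbifold is such a limit, which Huang and Ozuch proved in dimension four. The same method shows that compact Einstein manifolds with uniform bounds on Ricci curvature, diameter, volume and energy form finitely many deformation classes. In dimension four this answers a question of Anderson.
\end{abstract}

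\section{Introduction}
A Riemannian metric $g$ is Einstein if $\Ric(g)=\mu g$ for a real constant $\mu$. Sequences of such metrics can converge to orbifolds, and we study the conditions which an orbifold must satisfy in order to be such a limit. The dimension is $m\geq4$ throughout.

\subsection{Noncollapsing limits and bubble trees}
Let $\M=\M(m,\Lambda,D,V,E)$ be the set of isometry classes of closed Einstein $m$-manifolds with
\begin{equation}\label{bounds}
|\Ric|\le\Lambda,\qquad \mathrm{diam}\le D,\qquad \Vol\ge V,\qquad \int|\Rm|^{m/2}\le E .
\end{equation}
For $m=4$ the energy bound follows from the other three \cite{CN}. Degenerations in $\M$ have the following description.

\begin{theorem}[\cite{And89,BKN,Bando,AC}]\label{tree}
Every sequence in $\M$ has a subsequence $(M_i,g_i)$ which converges in the Gromov--Hausdorff sense to an Einstein orbifold $(M_0,g_0)$ with finitely many singular points, and for which there is a finite rooted tree of orbifolds $(N_a,g_a)$ as follows.
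\begin{itemize}
\item[(1)] The root is $(M_0,g_0)$, and the other vertices are nonflat Ricci-flat ALE orbifolds. The children of a vertex correspond to its singular points. At a point modelled on $\R^m/\Gamma$, where $\Gamma\ne\{1\}$ acts freely on $S^{m-1}$, the child is asymptotic to $\R^m/\Gamma$.
\item[(2)] Rescalings of $g_i$ converge to $g_a$ smoothly on compact subsets of the regular part of $N_a$.
\item[(3)] The rest of $M_i$ consists of one neck for each edge. A neck is an annulus $\{r_-\le r\le r_+\}$ whose dyadic pieces are, after scaling, smoothly close to annuli in $\R^m/\Gamma$. On it $r^2|\Rm|\le C\big((r_-/r)^\sigma+(r/r_+)^\sigma\big)$, with $C,\sigma>0$ independent of $i$.
\end{itemize}
\end{theorem}
We call the child at a singular point $p\in M_0$ the \textbf{outermost bubble} at $p$. It may have singular points of its own.

\subsection{Obstructions to resolution}
As in \cite{Yao}, a \textbf{resolution sequence} of $(M_0,g_0)$ is a sequence in some $\M$ converging to it. The first obstruction to resolution is due to Biquard \cite{Biq}, for Eguchi--Hanson bubbles, and Morteza--Viaclovsky \cite{MV} treated the Calabi metric. Ozuch \cite{Oz1,Oz2,Oz3} found an obstruction for every smooth bubble in dimension four. Huang--Ozuch \cite{HO} dealt with bubble trees in dimension four, and proved that spherical and hyperbolic $4$-orbifolds are isolated, even among Einstein orbifolds. In general dimensions, Yao \cite[Theorem 1.2]{Yao} obtained the obstruction when $\mu<0$ and the bubble is smooth. We remove both of these hypotheses.

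Let $W(0)$ be the Weyl tensor of $g_0$ at $p$, in geodesic coordinates. Let $W^\infty$ and $\cV$ be the asymptotic Weyl tensor and the renormalized volume of the outermost bubble, in the optimal coordinates of Wang--Yin \cite{WY}. The neck identifies the tangent cone at $p$ with the asymptotic cone of the bubble. We call the two coordinate systems \textbf{matched} if they respect this identification (Section \ref{sec-necks}). Put $\langle W,W'\rangle=W_{ijkl}W'_{ijkl}$ and $\omega_{m-1}=|S^{m-1}|$.

\begin{theorem}\label{main}
Let $(M_0^m,g_0)$ be a compact orbifold with $\Ric(g_0)=\mu g_0$, $\mu\in\R$, which admits a resolution sequence. Let $p$ be any singular point, modelled on $\R^m/\Gamma$, and let $(N,g_b)$ be the outermost bubble at $p$, smooth or not. Then, in matched coordinates,
\begin{equation}\label{obs}
\mu\cV+\frac{\omega_{m-1}}{4m(m-2)|\Gamma|}\,\langle W(0),W^\infty\rangle=0 .
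\end{equation}
Moreover, for every $A\in\mathfrak{so}(m)$ commuting with $\Gamma$,
\begin{equation}\label{obs2}
\langle W(0),A\cdot W^\infty\rangle=0 .
\end{equation}
\end{theorem}

\begin{remark}
(i) The Bianchi identity gives $W_{ikjl}W'_{iljk}=\frac12\langle W,W'\rangle$, so \eqref{obs} is the formula of \cite{Yao}. It is stated there for independent choices of the two coordinate systems, but they have to be matched. Otherwise averaging over $\mathrm O(m)$ would give $\mu\cV=0$, and this fails for smoothings of K\"ahler--Einstein surfaces with nodes \cite{BR}.

(ii) The proof uses only the neck at $p$ and the part of the tree below it. Hence \eqref{obs} and \eqref{obs2} also hold, with $\mu=0$, at every singular point of every bubble.
\end{remark}

Since $\cV<0$, we obtain a condition on the orbifold alone. In dimensions $m>4$ its last assertion was known for hyperbolic orbifolds with a $\mathbb Z_2$ point \cite[Theorem 1.4]{Yao}.

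\begin{theorem}\label{constant}
If a compact Einstein orbifold with $\mu\ne0$ admits a resolution sequence, then its Weyl tensor is nonzero at every singular point. In particular, no singular spherical or hyperbolic orbifold admits a resolution sequence.
\end{theorem}
The Kummer construction shows that $\mu\neq0$ is needed. Our method also has a global consequence.

\begin{theorem}\label{finite}
\begin{itemize}
\item[(1)] If $(M_i,g_i)$ is a resolution sequence of $(M_0,g_0)$, with Einstein constants $\mu_i$, then $\mu_i\Vol(g_i)^{2/m}=\mu\Vol(g_0)^{2/m}$ for all large $i$. Moreover, $(M_0,g_0)$ is the limit of a continuous path of smooth Einstein metrics.
\item[(2)] The set $\M$ meets only finitely many path components of the moduli spaces of Einstein metrics, and $\mu\Vol^{2/m}$ takes finitely many values on it.
\end{itemize}
In particular, closed $4$-manifolds with $\Ric=3g$ and $\Vol\ge V$ have finitely many volumes and form finitely many deformation classes.
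\end{theorem}
The finiteness of the number of components in dimension four is posed as an open question in \cite[Section 5]{And10}.

Like \cite{Yao}, we keep the energy bound in \eqref{bounds}, and we do not know whether Theorem \ref{constant} holds for isolated singular points without it. This concerns even $m\ge6$ only. For $m=4$ the bound is automatic, and for odd $m$ the only possible link, $\mathbb{RP}^{m-1}$, bounds no compact manifold.

The main step is a \L ojasiewicz-type inequality for the Einstein--Hilbert functional near a tree (Theorem \ref{loj}). An inequality of this type near one smooth ALE metric is due to Deruelle--Ozuch \cite{DO}. For four-dimensional Ricci-flat trees with an ALE root it is proved in the preprint \cite{OAI}. The scheme we use, namely a finite-dimensional reduction with complex neck lengths followed by selection of a path of finite variation, appears there. We need all dimensions, compact roots with $\mu\ne0$, and a connectedness statement, so we give full proofs and use no result of \cite{OAI}.

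\subsection{Outline of the paper}
\begin{itemize}
\item Section 2 sets up ALE orbifolds, necks and trees, and Section 3 fixes a gauge on a tree.
\item Section 4 proves a curve selection theorem for functions with power-logarithmic expansions. It combines Ilyashenko's quasianalyticity principle \cite{Il} with local monomialization in the manner of \cite{RSW,KRS}.
\item Section 5 shows that Einstein necks depend on their length through such functions.
\item Section 6 carries out a finite-dimensional reduction in the spirit of \cite{Koiso,Oz2}, and proves the inequality and Theorem \ref{finite}.
\item Section 7 replaces everything outside the outermost bubble by an ALE end, and Section 8 proves Theorems \ref{main} and \ref{constant}.
\end{itemize}

\subsection{Index of notations}
\begin{itemize}
\item $g_E$, $\Delta$, $r$: the Euclidean metric, Laplacian and radius. On $\R^m/\Gamma$ we work with equivariant objects on the cover.
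\item $s=O(\phi)$, for a tensor on an annulus or an end: $|\partial^ks|\le C_kr^{-k}\phi$, uniformly in $i$.
\item $G=\Ric-\frac12\mathrm{scal}\cdot g$: the Einstein tensor.
\item $\beta=m-\frac94$ and $\beta'=m-\frac52$: decay rates, with $\frac{m-2}2<\beta'<\beta<m-2$.
\item $L_e,\ell_a,\tau,d,w,\cE$: neck lengths, scales, neck coordinates, weight and action, defined in Section \ref{sec-trees}.
\end{itemize}

\section{Preliminaries and set-up}
\subsection{ALE orbifolds}
Our curvature convention is $g_{ij}=\delta_{ij}-\frac13R_{ikjl}x^kx^l+\cdots$ in geodesic coordinates. By \cite[Theorem 1.2]{WY}, the end of a Ricci-flat ALE orbifold $(N,g_b)$ has \textbf{optimal coordinates}, in which
\begin{equation}\label{optimal}
(g_b)_{ij}=\delta_{ij}+W^\infty_{ikjl}\frac{x^kx^l}{r^{m+2}}+O(r^{-m-1})
\end{equation}
for an algebraic Weyl tensor $W^\infty$. Then $\det g_b=1+O(r^{-m-1})$, so the limit
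\[\cV=\lim_{R\to\infty}\big(\Vol_{g_b}(N\setminus\{r>R\})-\Vol_{g_E}(B_R/\Gamma)\big)\]
exists. We recall the argument for its sign, because we need it for orbifolds.

\begin{lemma}[\cite{BH,WY}]\label{negative}
If $N$ is not flat, then $\cV<0$.
\end{lemma}
\begin{proof}
Since $\Delta_{g_b}r^2=2m+O(r^{-m-1})$, there is a solution $u=r^2+br^{2-m}+O(r^{3/2-m})$ of $\Delta_{g_b}u=2m$. The divergence theorem gives $(2-m)b\,\omega_{m-1}/|\Gamma|=2m\cV$. The tensor $T=\nabla^2u-2g_b$ has zero trace and divergence, and $T(\partial_r,\partial_r)=(m-1)(m-2)br^{-m}+o(r^{-m})$. Hence
\[\int_N|T|^2=\lim_{R\to\infty}\int_{r=R}T(\nabla u,\partial_r)=-4m(m-1)\cV .\]
If $T=0$, then $\nabla u$ generates homotheties fixing a minimum point of $u$, and $N$ is flat.
\end{proof}

\subsection{Necks}\label{sec-necks}
On $\{r_-\le r\le r_+\}$ put $w=(r_-/r)^\theta+(r/r_+)^\theta$, where $0<\theta<1$.

\begin{lemma}\label{right}
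For integers $j,k\ge0$, the operator $\Delta:r^jwC^{k+2,\alpha}\to r^{j-2}wC^{k,\alpha}$ between scale-invariant H\"older spaces has a right inverse, bounded independently of $r_+/r_-\geq4$.
\end{lemma}
\begin{proof}
For $\gamma\notin\mathbb Z$, $\Delta:r^\gamma C^{k+2,\alpha}\to r^{\gamma-2}C^{k,\alpha}$ is an isomorphism on $\R^m\setminus\{0\}$. Extend the source slightly and split it at $r=\sqrt{r_-r_+}$. Use $\gamma=j-\theta$ for the inner part and $\gamma=j+\theta$ for the outer part.
\end{proof}

Fix $\theta\le\min(\frac14,\frac\sigma2)$ with $1/\theta\in\mathbb N$.

\begin{lemma}\label{charts}
After shortening by a fixed amount, each neck of Theorem \ref{tree} has harmonic coordinates in which $g_i-g_E=O(w^2)$.
\end{lemma}
\begin{proof}
We patch charts as in \cite{BKN}; see \cite{Oz1} for a finer result when $m=4$. By elliptic regularity the curvature bound holds with derivatives. The cover of a dyadic piece is simply connected, so it has equivariant coordinates with $g_i-g_E=O(w^2)$. Up to $O(rw^2)$, consecutive charts differ by an isometry which intertwines the group actions. It fixes the origin because $\Gamma\ne\{1\}$ acts freely on the sphere. Compose the charts successively with these isometries and interpolate. The errors do not accumulate, since the isometries are exact. Shortening the neck makes the constant in $O(w^2)$ small. Then Lemma \ref{right}, with exponent $2\theta$, and a Neumann series solve $\Delta_{g_i}(x+Y)=0$ with $Y=O(rw^2)$.
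\end{proof}

Along a subsequence these charts converge, at one scale, to harmonic coordinates near the singular point of the parent. At the other scale they converge to harmonic ALE coordinates on the child. Geodesic coordinates and optimal coordinates are \textbf{matched} if they agree with these two limits up to $o(r)$. This can always be arranged by orthogonal transformations.

\subsection{Gluing along a tree}\label{sec-trees}
Consider a tree as in Theorem \ref{tree}(1), with harmonic coordinates at the singular points and ends. We allow the root $(N_o,g_o)$ to be either compact with Einstein constant $\mu$, or Ricci-flat ALE. In the second case $\mu=0$, and ``the end'' means the coordinate region $\{r\ge1\}$ of the root.

Fix a small $r_0$. For an edge $e$ from $a$ to its child $c$, identify the coordinates $x$ on $N_a$ and $x'$ on $N_c$ by $x=r_0^2e^{-2L_e}x'$. For large $L=(L_e)$ this gives a manifold $M_L$. Define scales by $\ell_o=1$ and $\ell_c=r_0^2e^{-2L_e}\ell_a$. The neck of $e$ is $\{|x|\le r_0,\ |x'|\ge r_0^{-1}\}$. On it we put
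\[\tau=L_e+\log(|x|/r_0)\in[-L_e,L_e],\qquad d=L_e-|\tau|,\qquad w=e^{-\theta d},\]
and we write a metric as $\ell_a^2(g_E+u)$ in the coordinates $x$. This $w$ is comparable to the previous one.

\begin{definition}\label{converge}
Metrics $g_i$ on $M_{L^i}$ \textbf{converge to the tree} if:
\begin{itemize}
\item every $L^i_e\to\infty$, and $\ell_a^{-2}g_i\to g_a$ locally smoothly on the regular part of $N_a$;
\item on the necks the coordinates are $g_i$-harmonic and $u=O(w^2)$;
\item $g_i-g_E=O(r^{-\beta})$ on the end, if there is one.
\end{itemize}
\end{definition}
By Lemma \ref{charts}, every resolution sequence has, up to diffeomorphisms, a subsequence which converges to a tree. Decreasing $r_0$ makes the constant in $u=O(w^2)$ as small as we like.

For a compact root let $\cE(g)=\int(\mathrm{scal}-(m-2)\mu)\,d\Vol$. For an ALE root let
\[\cE(g)=\lim_{R\to\infty}\Big(\int_{M_L\setminus\{r>R\}}\mathrm{scal}\,d\Vol-\int_{r=R}(\partial_jg_{ij}-\partial_ig_{jj})\frac{x^i}r\Big).\]
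The flux cancels the part of the integrand which is linear in $g-g_E$. The remainder is integrable when the decay rate exceeds $\frac{m-2}2$. In both cases integration by parts gives
\begin{equation}\label{variation}
d\cE_g(h)=-\int\Big\langle G(g)+\tfrac{m-2}2\mu g,\,h\Big\rangle\,d\Vol .
\end{equation}
By the Bianchi identity, $\cE$ is invariant under isotopies with displacement $O(r^{1-\beta'})$ on the end.

\section{Gauge fixing}
Let $r_L$ be a smooth function comparable to $\ell_a$ on the compact part of $N_a$, and equal to $\ell_a|x|$ on the necks and the end. Extend $w$ by $1$ on the compact parts and by $r^{-\beta'}$ on the end, and smooth it. The metrics $r_L^{-2}g_i$ have uniformly bounded geometry. Let $H^s_w$ be $w$ times their Sobolev space. A variation $h$ of the metric is measured by the norm of $r_L^{-2}h$.

On $N_a$ take a convex combination of the Levi-Civita connection of $g_a$ and the flat connections of the harmonic charts, equal to the latter on the necks and the end. These define a connection $\bar\nabla$ on $M_L$. Put
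\[B(g)^k=g^{ij}\big(\Gamma(g)^k_{ij}-\bar\Gamma^k_{ij}\big).\]
Then $B(g_a)=0$. On a neck, $B(g)=0$ means that the coordinates are harmonic.

\begin{proposition}\label{gauge}
Let $g_i$ converge to a tree and let $s$ be large. There are finite-dimensional spaces $\cK_a$ of smooth vector fields on $N_a$, supported away from the necks and the end, and vector fields $X_i\to0$ in $H^s_w$, such that $\phi_i=\overline{\exp}X_i$ satisfies $B(\phi_{i*}g_i)\in\bigoplus_a\cK_a$.
\end{proposition}
\begin{proof}
The field $-B(\phi_*g)\circ\phi$ is the tension field of $\phi:(M_L,g)\to(M_L,\bar\nabla)$. So we solve
\[\mathrm{tension}(\overline{\exp}X)+\sum_a\ell_a^{-2}Y_a\circ\overline{\exp}X=0,\qquad Y_a\in\cK_a .\]
After parallel transport and multiplication by $r_L^2$, the left side is a smooth map $H^s_w\times\bigoplus\cK_a\to H^{s-2}_w$ with uniformly bounded second derivative near $0$. Its value at $0$ tends to zero. Indeed it vanishes on the necks, tends to zero locally on each $N_a$, and is dominated on the end because $\beta'<\beta$. By the implicit function theorem it suffices to find a uniformly bounded right inverse of the linearization $P_i$.

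On the regular part of $N_a$, the $X$-part of $P_i$ converges to an operator $P_a$ of Laplace type, asymptotic to the flat Laplacian on each end. Continue $w=e^{-\theta d}$ to all $d\geq0$. The rates $r^{1\pm\theta}$ and $r^{1-\beta'}$ of $X$ have noninteger exponents, so $P_a$ is Fredholm \cite{LM}. By unique continuation no nonzero element of the cokernel vanishes on a ball. We can therefore choose a complement $\cK_a$ to the range, supported in a small ball. Let $S_a$ be a right inverse of $(X,Y)\mapsto P_aX+Y$.

Split $f=\sum f_a$ by cutoffs at the middles of the necks. Put $Sf=\sum\chi_aS_af_a$, where $\chi_a$ cuts off at $\tau$-distance $T$ beyond the middles. There the weight of $N_a$ is $e^{-2\theta T}$ times that of $M_L$. Hence $\|P_iS-1\|\le Ce^{-2\theta T}+o(1)$, and we fix $T$ large.
\end{proof}

\section{Curve selection}
The notation of this section is independent of the rest of the paper.

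\subsection{Dulac germs}
Let $\Omega_K=\{L\in\C:\re L>K\log(2+|L|)\}$. Consider bounded holomorphic maps $\nu$ from some $\Omega_K$ to the complexification of a real Banach space, real on the real axis. We call $\nu$ a \textbf{Dulac germ} if, as $L\to+\infty$ on the real axis,
\[\nu(L)\sim\nu(\infty)+\sum_{j\ge1}e^{-j\theta L}P_j(L)\]
for some $\theta>0$ and polynomials $P_j$. The series may diverge.

\begin{lemma}\label{dulac}
\begin{itemize}
\item[(1)] For a Dulac germ, the remainder after the terms $j\le N$ is $O(|L|^{C_N}e^{-N\theta\re L})$ on some $\Omega_{K'}$.
\item[(2)] Let $\nu$ be bounded, holomorphic and real as above, and put $\mathsf D\nu(L)=\nu(L+2\pi i/\theta)-\nu(L)$. If $\mathsf D^N\nu=O(e^{-N\theta\re L})$ on every horizontal half-strip, for every $N$, then $\nu$ is a Dulac germ.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The map $L=\zeta+2K\log\zeta$ sends a half-plane $\re\zeta>C$ into $\Omega_K$, and its image contains some $\Omega_{K'}$. The remainder, divided by a power of $\zeta$, is bounded there and is $O(e^{-N\theta\zeta})$ on the real axis. Multiply it by $e^{N\theta\zeta}$ and apply the Phragm\'en--Lindel\"of principle in the two quadrants.

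(2) Put $z=e^{-\theta L}$ and $a=N-\frac12$. Call $\psi$ good if it is a polynomial in $(z,L)$ plus a term which is $O(|z|^a)$ on every half-strip. We claim that if $\psi$ is bounded and $\mathsf D\psi$ is good, then $\psi$ is good. Since $\mathsf D$ is onto on polynomials in $(z,L)$, we may assume that $\mathsf D\psi=O(|z|^a)$, with $\psi$ of polynomial growth in $L$. Cauchy's formula on a slit disc in the $z$-plane writes $\psi$ as a function holomorphic at $0$ plus $\pm\frac1{2\pi i}\int_{\rm slit}\mathsf D\psi(\zeta)(\zeta-z)^{-1}d\zeta$. Expanding the kernel to order $N$ shows that this is a polynomial of degree $<N$ plus $O(|z|^a)$, on closed sectors avoiding the slit. The polynomials for overlapping sectors agree, which proves the claim.

Apply the claim to $\mathsf D^{N-1}\nu,\dots,\nu$ in turn. As $N$ is arbitrary we get the expansion, and its $z^0$ term is constant because $\nu$ is bounded.
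\end{proof}

Call $f(L,v)=F(\nu_1(L_1),\dots,\nu_k(L_k),v)$, $v\in\R^n$, \textbf{admissible} if the $\nu_j$ are Dulac germs and $F$ is real analytic near $(\nu_1(\infty),\dots,\nu_k(\infty),0)$.

\begin{theorem}\label{select}
Let $f_1,\dots,f_q$ be admissible, and let $x_i=(L^i,v^i)$ be real with all $L^i_j\to\infty$ and $v^i\to0$. After passing to a subsequence, there is a real analytic path $\gamma(s)=(L(s),v(s))$ with the same limits as $s\to\infty$, such that:
\begin{itemize}
\item[(1)] $\int_\gamma\big(|dv|+\sum_je^{-\eta L_j}|dL_j|\big)<\infty$ for every $\eta>0$;
\item[(2)] each $f_a$ vanishes either at all $x_i$ and on all of $\gamma$, or at none of these points, and $f_a(x_i)=O(f_b(x_i))$ implies $f_a=O(f_b)$ on $\gamma$;
\item[(3)] if $f_a(x_i)=0$, then every $x_i$ is joined to $\gamma$ by a real path in $\{f_a=0\}$.
\end{itemize}
\end{theorem}
A path selection theorem giving (1) and (2) is in \cite{OAI}. We will obtain all three parts by changing variables until each $f_a$ is zero or a monomial times a unit.

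\subsection{Charts}
A \textbf{chart} $X=X_p$ with $n$ parameters $v_j$ and $p$ scales $\Lambda_1,\dots,\Lambda_p$ is defined recursively, together with domains $D_a(K)$ and algebras $\cO_a\subset\cC_a$.

At level $0$ we take $X_0=\C^n$, $D_0(K)=\{\max|v_j|<1/K\}$ and $\Lambda_0=1$, and $\cO_0=\cC_0$ is the algebra of real analytic germs at $0$. At any level $a$, a \textbf{monomial} is a function $\exp(\sum_{1\le b\le a}c_b\Lambda_b)$ with $c_b\in\R$, and a \textbf{unit} is an element of $\cO_a$ with nonzero limit. A \textbf{normal} element is a monomial times a unit.

The scale $\Lambda_a$ is of one of two kinds. If it is \textbf{free}, then $X_a=X_{a-1}\times\C$ and $\Lambda_a$ is the new coordinate. If it is \textbf{bound}, then $X_a=X_{a-1}$ and $\Lambda_a$ is a normal element of $\cC_{a-1}$. Consider the points over $D_{a-1}(K)$ where $\re\Lambda_a>K\re\Lambda_{a-1}$, and let $D_a(K)$ be the union of the components of this set which contain real points. Germs, limits and $O(\cdot)$ refer to $D_a(K)$ as $K\to\infty$. The algebra $\cC_a$ consists of the holomorphic germs, real at real points, which have an expansion
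\[f\sim\sum_\alpha e^{-\alpha\Lambda_a}f_\alpha,\qquad \alpha\in\R,\quad f_\alpha\in\cC_{a-1}.\]
This means that, for each $N$, finitely many $\alpha\le N$ occur and their terms add up to $f+O(e^{-N\Lambda_a})$. We have $f\in\cO_a$ if all $\alpha\ge0$ and $f_0\in\cO_{a-1}$.

Finally, a chart carries a \textbf{marked sequence} of real points which lies eventually in every $D_p(K)$. In particular $\Lambda_1$ is free. The ratio of two distinct monomials tends to $0$ or $\infty$. The following facts hold by induction on $a$.
\begin{itemize}
\item[(a)] Elements of $\cC_a$ are $O(e^{C\Lambda_a})$. Elements of $\cO_a$ have real limits. By Taylor's formula, real analytic functions of them lie in $\cO_a$. The same definitions and facts apply to Banach-valued germs.
\item[(b)] The scales have gradient $O(e^{C\Lambda_{a-1}})$. So, given $\eps$ and $K$, the polydisc of radius $|e^{-\eps\Lambda_a}|$ about a point of $D_a(K')$ lies in $D_a(K)$ for large $K'$, and the scales vary by $o(1)$ on it. By Cauchy's estimate, if $f=O(e^{C\Lambda_a})$ then every derivative of $f$ is $O(e^{(C+\eps)\Lambda_a})$. Hence $\cC_a$ is closed under differentiation.
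\end{itemize}

\begin{lemma}\label{qa}
Let $p\ge1$. For large $K$ the real part of $D_p(K)$ is connected. There is a real analytic path $\gamma$, eventually in every $D_p(K)$, along which each element of $\cO_p$ has finite variation. If $f\in\cC_p$ and all its derivatives are $O(e^{-N\Lambda_p})$ along $\gamma$ for every $N$, then $f=0$.
\end{lemma}
\begin{proof}
\textbf{Step 1: Normalization.} Let $\Lambda_b=\mathfrak mU$ be bound, and let $\Lambda_j$ be the top scale in the monomial $\mathfrak m$. Taking the coefficient with $\alpha=0$ repeatedly gives $U=U'+O(e^{-c\Lambda_{j+1}})$ with $U'\in\cO_j$. Then $\mathfrak m(U-U')$ lies in $\cO_{b-1}$ and tends to $0$. So replacing $U$ by $U'$ changes neither the germs, nor the algebras, nor the normal elements. We make this replacement for every bound scale.

Use the coordinates $v$, $\Lambda_1$ and $\kappa_b=\Lambda_b/(\Lambda_{b-1}\Lambda_1)$ for the free $b\ge2$. Let $\partial=\partial/\partial\Lambda_1$, and let $\gamma$ be the line $v=0$, $\kappa=1$. Put $T_0=\log\Lambda_1$ and $T_l=\Lambda_l$ for $l\ge1$. Then
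\begin{equation}\label{logs}
\log\Lambda_b=\sum_{0\le l<b}c_{bl}T_l+\log U_b+(\text{a function of }\kappa),
\end{equation}
where $U_b$ is a unit of $\cO_j$ and $j$ is the top index with $c_{bj}\neq0$. The last nonzero entry of the vector $c_b-c_{b-1}$ is positive, where $c_0=0$. For free $b$ this is clear, and for bound $b$ it follows by comparing $\Lambda_b$ with the previous bound scale, or with $1$, on the marked sequence.

\textbf{Step 2: Derivatives.} Call a sequence \emph{almost real} if it lies eventually in every $D_b(K)$ and the arguments of its scales tend to $0$. Along such sequences we claim that
\begin{equation}\label{der}
\begin{gathered}
\arg\partial T_b\to0,\qquad \partial T_{b-1}=o(\partial T_b),\qquad \partial T_b=O(\Lambda_b^C),\\
\partial f=O(e^{-c\Lambda_1})\quad\text{for } f\in\cO_b\text{ and some }c=c(f)>0.
\end{gathered}
\end{equation}
The first line is clear for $b=1$. Assume \eqref{der} below level $b$. Then $\partial\log U_b=o(\partial T_0)$. By \eqref{logs}, each of $\partial\log\Lambda_b$ and $\partial\log(\Lambda_b/\Lambda_{b-1})$ is asymptotic to a positive multiple of some $\partial T_l$ with $l<b$. This gives the first line. The second follows from $f=f_0+O(e^{-c\Lambda_b})$ and (b), since the coefficients of $\partial$ are $O(\Lambda_b^C)$.

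In particular, all ratios $\Lambda_b/\Lambda_{b-1}$ increase with $\Lambda_1$ on the real part of $D_p(K)$, for large $K$. So this set is preserved when $\Lambda_1$ increases. By \eqref{logs} and induction on $b$, the ratios tend to infinity with $\Lambda_1$, locally uniformly in real $v\in D_0(K)$ and $\kappa>0$. Hence the real part is connected, and $\gamma$ enters every $D_p(K)$. Finite variation follows from \eqref{der}.

\textbf{Step 3: Half-planes.} We prove two statements by induction.
\begin{itemize}
\item[$(S_a)$] In the variable $T_a$, the projection of $\gamma$ to $X_a$ extends holomorphically to a horizontal half-strip of any given width, and is almost real there.
\item[$(H_a)$] For $a\ge1$ and large $K$, in the variable $Z_a=\Lambda_a-K\Lambda_{a-1}$, it extends to a holomorphic map from a right half-plane to $D_a(K)$.
\end{itemize}
The statement $(S_0)$ is trivial. Let $j<a$ be the top index of $c_a$, and work on a wide half-strip in $\zeta=T_j$. For $j<b\le a$ we have $U_b\in\cO_j$, so \eqref{logs} continues $\Lambda_b$ and $Z_b=\Lambda_b-K\Lambda_{b-1}$ to the strip. By \eqref{der} at level $j$, $\partial(\Lambda_{b-1}/\Lambda_b)=o(\partial T_0)$ there. Consequently $d\log Z_a/d\zeta\to c_{aj}>0$, and the $\zeta$-derivatives of $\log Z_b$ and $\log(Z_a/Z_b)$ have positive real part for $j<b<a$.

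The first fact shows that $\zeta$ is a holomorphic function of $Z_a$ on a right half-plane. Integrating the second from the real axis gives $|\arg Z_b|\le|\arg Z_a|<\pi/2$ there. Thus $\re\Lambda_b>K\re\Lambda_{b-1}$ for $j<b\le a$, which is $(H_a)$.

On this half-plane each $\Lambda_b$ with $b<a$ has positive real part, and it is $o(Z_a)$ on the real axis. By the Harnack and Schwarz--Pick inequalities, $d\Lambda_b/dZ_a\to0$ on horizontal half-strips. Hence $d\Lambda_a/dZ_a\to1$, and $(S_a)$ follows.

\textbf{Step 4: Uniqueness.} The function $e^{-C\Lambda_p}f$ is bounded on a half-plane given by $(H_p)$, and it decays faster than every exponential on the real axis. By the Phragm\'en--Lindel\"of principle it vanishes. The same holds for all derivatives of $f$. By analyticity they all vanish at one fixed point of $\gamma$, and $D_p(K)$ is connected.
\end{proof}

Here are the consequences we need. A germ with zero expansion is zero. If $f=O(e^{-N\Lambda_p})$, then $f_\alpha=0$ for $\alpha<N$. Indeed, the first such coefficient and its derivatives are $O(e^{-c\Lambda_p})$ along $\gamma$, so it vanishes by the lemma at level $p-1$, or trivially if $p=1$. Therefore expansions are unique, and a real holomorphic germ which is approximated to every order by elements of $\cC_p$ lies in $\cC_p$. Finally, a nonzero $f$ is a monomial times an element $g_*(v)+O(e^{-c\Lambda_1})$ of $\cO_p$ with $g_*\not\equiv0$. Letting $\Lambda_1\to\infty$ with $v$ and $\kappa$ fixed shows that $\cO_p$ is exactly the set of bounded elements of $\cC_p$.

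\subsection{Monomialization}
Write $Y\times\C$ for a chart $Y$ with one more parameter $y$, on which no scale depends. A \textbf{refinement} $\pi:X'\to X$ is a real holomorphic map with the following properties. It sends $D'(K')$ into any given $D(K)$ for large $K'$. It sends the marked sequence to a subsequence of the marked sequence. It pulls $\cC$ back into $\cC'$ and normal elements back to normal elements, and so does its product with the identity of $\C^l$, for every $l$. We call $\pi$ \textbf{tame} if it is a local biholomorphism, $n$ and $p$ are unchanged, and $\pi^*\Lambda_a-\Lambda'_a\to0$. A tame refinement pulls nonzero germs back to nonzero germs. We use five constructions.

\begin{itemize}
\item[(R1)] \emph{Lifting.} A refinement of $X_a$ whose scales are $o(\Lambda_{a+1})$ on the marked sequence extends to $X_p$. Keep the higher free scales, and pull back the higher bound scales and the coefficients of expansions.

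\item[(R2)] \emph{Inserting a scale.} If $\Lambda_l\ll S_i\ll\Lambda_{l+1}$ on the marked sequence, where $\Lambda_{p+1}=\infty$, we may insert a free scale with marked values $S_i$. Forgetting it is a refinement, by (R1).

\item[(R3)] \emph{Substitution.} If $f\in\cC(Y\times\C)$, $\phi\in\cO(Y)$ and $\phi\to0$, then $f(\cdot,\phi)\in\cC(Y)$. To see this, write $\phi=\phi_0+O(e^{-c\Lambda_p})$. By induction on $p$ we can substitute $\phi_0$ in the coefficients of $f$ and of its derivatives. Then apply Taylor's formula at $\phi_0$, and (b). In particular $y=\phi+y'$ is a tame refinement. So is $y=\mathfrak m(c_0+y')$, if the monomial $\mathfrak m$ tends to $0$ and $y/\mathfrak m\to c_0$ on the marked sequence.

\item[(R4)] \emph{Implicit functions.} If $g\in\cO(Y\times\C)$ tends to $0$ and $\partial_yg$ is a unit, then $g(\cdot,\phi)=0$ for some $\phi\in\cO(Y)$ tending to $0$. The root exists and is holomorphic by contraction. By induction $g_0$ has a root at level $p-1$. The Newton iterates starting from it lie in $\cO(Y)$ by (R3), and they approximate $\phi$ to every order.

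\item[(R5)] \emph{Freeing a parameter.} Suppose that a parameter $y$ of $X$ is $O(e^{-2c\Lambda_p})$ on the marked sequence, with $c>0$ and $p\ge1$. By (b), the slice $Y=\{y=0\}$ is a chart. The substitution $y=e^{-c\Lambda_p|_Y}y'$ is a tame refinement $Y\times\C\to X$, because (b) and Taylor's formula give
\begin{equation}\label{taylor}
f=\sum_{j<N}a_jy'^j+O(e^{(C-Nc)\Lambda_p}),\qquad a_j=\tfrac1{j!}\big(e^{-jc\Lambda_p}\partial_y^jf\big)\big|_Y\in\cC(Y),
\end{equation}
with $C$ independent of $N$.
\end{itemize}

Given numbers $y_i\ne0$, subtract from $\log|y_i|$ multiples of the scales, from the top down, passing to subsequences. On the marked sequence we obtain
\begin{equation}\label{dich}
\log|y_i|=\sum_bc_b\Lambda_b+S_i,
\end{equation}
where either $S_i$ converges or $\Lambda_l\ll|S_i|\ll\Lambda_{l+1}$ for some $l\ge0$. Call a parameter \textbf{wild} if, along a subsequence, its marked values are zero or satisfy the second alternative.

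\begin{proposition}\label{mono}
Any finitely many elements of $\cC(X)$ become zero or normal on some refinement.
\end{proposition}
\begin{proof}
\textbf{Step 1: A wild parameter $y$ can be removed.} If its marked values are zero, restrict to $y=0$. Otherwise let $a$ be the largest of $l$ and the indices $b$ with $c_b\ne0$ in \eqref{dich}. If $a\ge1$, then $y=O(e^{-2c\Lambda_a})$ on the marked sequence. By (R5) and (R1) we may therefore assume that $X_a=Y\times\C$, which is automatic if $a=0$. Insert the scale $|S|$ in $Y$, substitute $y=\pm\exp(\sum c_b\Lambda_b+S)$, and lift. This gives a refinement with $n-1$ parameters.

By induction on $n$, and treating the elements one at a time, it now suffices to prove the following.

\textbf{Claim.} If $f\ne0$, there is a tame refinement on which $f$ is normal or some parameter is wild.

We use induction on $n+p$. If $n=0$, then $f$ is normal. If $p=0<n$, every parameter is wild. Below we stop as soon as a wild parameter appears in the full chart.

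\textbf{Step 2: Reduction to a product.} Apply the claim to the first nonzero coefficient $f_\alpha$ on $X_{p-1}$, and lift. If $f_\alpha$ becomes normal, so does $f$. Otherwise some parameter $y$ is wild for $X_{p-1}$ but not for $X_p$. Then $c_p<0$ in \eqref{dich}, so (R5) applies. By induction, we can make any finitely many elements of $\cC(Y)$ zero or normal by a tame refinement.

Some $a_j$ in \eqref{taylor} is nonzero, because $D_p(K)$ is connected. Make it normal, and choose $N>j$ so that the remainder is $O(e^{-\Lambda_p}a_j)$. Make $a_0,\dots,a_{N-1}$ zero or normal, and divide $f$ by the largest of their monomials. We get $g\in\cO(Y\times\C)$ whose limit in the $Y$ variables is a nonzero polynomial in the last parameter, again called $y$. Let $d$ be its order of vanishing at $0$. If $d=0$, then $g$ is a unit and we are done.

\textbf{Step 3: Lowering $d$.} By (R4) and a translation we may assume that $\partial_y^{d-1}g=0$ on $y=0$. Then
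\[g=\sum_{j\le d-2}b_jy^j+(c+o(1))y^d,\qquad b_j\in\cO(Y),\quad c\ne0 .\]
Make the $b_j$ zero or normal. Since $y$ is not wild, $y/\mathfrak m\to c_0\ne0$ on the marked sequence for some monomial $\mathfrak m$. Substitute $y=\mathfrak m(c_0+y')$, and divide by the largest of the monomials of $\mathfrak m^d$ and the $b_j\mathfrak m^j$. The new limit is $P(c_0+y')$, where $P\ne0$ has degree at most $d$ and no term of degree $d-1$. Such a polynomial cannot vanish to order $d$ at $c_0\neq0$. So $d$ has decreased, and we repeat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{select}]
Adding an unused variable, we may assume that $k\ge1$. Take a limiting direction of $L^i$, project along it, and repeat. Along a subsequence we get affine coordinates $(A_1,\dots,A_l,v')$ on $\R^k$ with $1\ll A_1\ll\dots\ll A_l$ and $v'\to0$.

Start from the chart with parameters $(v,v')$ and no scales, and add $A_1,A_2,\dots$ in turn as follows. Apply \eqref{dich} to $A_a$. If $S$ converges, adjoin $S-\lim S$ as a parameter, and otherwise insert the scale $|S|$. Now $A_a$ is normal and dominates all scales on the marked sequence, so we add it as a bound scale.

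In the final chart each $L_j$ is an affine function of the $A_a$ and $v'$, with positive leading coefficient. If its leading term is the scale $\Lambda_b$, then $L_j\in\cC_{b-1}$ and $\re L_j/\log|L_j|\to\infty$. By Lemma \ref{dulac}(1) and (a), the functions $e^{-\eta L_j}$, $\nu_j(L_j)$ and $f_a$ lie in $\cO$.

Refine the chart so that each $f_a$ is zero or normal, and take the image of the path of Lemma \ref{qa}. Finite variation of $v$ and $e^{-\eta L_j}$ gives (1). Comparison of monomials gives (2). Connectedness of the real domain gives (3).
\end{proof}

\section{Einstein necks of complex length}
For $g=g_E+u$ put $Ju=(u,r\partial u,r^2\partial^2u)$. DeTurck's formula reads
\begin{equation}\label{deturck}
r^2\big(\Lie_{B(g)}g-2\Ric(g)\big)=r^2\Delta u-Q(Ju),
\end{equation}
where $Q$ is analytic and vanishes to second order at $0$. So a metric $\ell_a^2(g_E+u)$ with Einstein constant $\lambda$, in harmonic coordinates on the neck $[-L,L]\times S^{m-1}$, satisfies
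\begin{equation}\label{neck}
f:=r^2\Delta u=Q(Ju)+\kappa e^{2(\tau-L)}(g_E+u),\qquad \kappa=-2\lambda\ell_a^2r_0^2 .
\end{equation}
Let $u_k$ be the part of $u$ in spherical harmonics of degree $k$, and let $k^*=k+m-2$. Define $u_k^\pm$ by $u_k=u_k^++u_k^-$ and $\partial_\tau u_k=ku_k^+-k^*u_k^-$. Then
\begin{equation}\label{modes}
\begin{aligned}
u_k^-(\tau)&=e^{-k^*(\tau+L)}b_k^--\frac1{k+k^*}\int_{-L}^\tau e^{-k^*(\tau-\sigma)}f_k(\sigma)\,d\sigma &&(k\ge0),\\
u_k^+(\tau)&=e^{k(\tau-L)}b_k^+-\frac1{k+k^*}\int_\tau^Le^{k(\tau-\sigma)}f_k(\sigma)\,d\sigma &&(k\ge1),\\
u_0^+(\tau)&=e^{-\theta L}b_0^++\frac1{m-2}\int_0^\tau f_0(\sigma)\,d\sigma .
\end{aligned}
\end{equation}
We call $b=(b^+,b^-)$ the \textbf{data} of $u$, and measure it in $H^{m+3}(S^{m-1})$.

\begin{proposition}\label{neckprop}
There is $\eps_0>0$ such that, for large $L$ and $\|b\|+|\kappa|<\eps_0$, equation \eqref{neck} has a solution $u(L;b,\kappa)$ with data $b$ and the following properties.
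\begin{itemize}
\item[(1)] $Ju$ and its first derivatives in $(b,\kappa)$ are bounded by $Cw$. For small $\kappa$, every solution which is sufficiently small in $wC^{m+5}$, independently of $L$, belongs to this family.
\item[(2)] The derivative $\partial_Lu$ at fixed $\tau-L$ is bounded, and is at most $Ce^{-\theta L}$ for $\tau\ge0$.
\item[(3)] Consider the restrictions of $u$ to the collars $\{1\le d\le4\}$, in a fixed $H^s$, and finitely many integrals $\int_{d\ge3}e^{j(\tau-L)}q(Ju)$, where $j\geq0$ is an integer, $q$ is analytic at $0$ and $j+\mathrm{ord}_0q\ge2$. After decreasing $\eps_0$, these are Dulac germs in $L$, with values in the bounded holomorphic maps on the complex ball $\|b\|+|\kappa|<\eps_0$.
\end{itemize}
\end{proposition}
\begin{proof}
\textbf{Step 1: Solving on a contour.} Let $L$ be complex, and put $d=\re L-|\re\tau|$, $w=e^{-\theta d}$ and $\rho=\frac14\min(d,1)$. Take a contour through $-L,0,L$ which is a graph over the real axis, is horizontal for $d\le4$, and satisfies
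\begin{equation}\label{slope}
|d\tau|\le2w^{-1}\,d\re\tau .
\end{equation}
For functions on the contour put
\[\|f\|_j=\sum_k(1+k)^m\sup_\tau e^{k\rho}w^{-j}\|f_k(\tau)\|_{L^2(S^{m-1})}.\]
A product of harmonics of degrees $k\le l$ has at most $2k+1$ components, of degrees at most $k+l$, and $\|f_k\|_\infty\le C(1+k)^{(m-2)/2}\|f_k\|_{L^2}$. Hence $\|fg\|_{j+j'}\le C\|f\|_j\|g\|_{j'}$.

Given $(b,f)$, define $Ju$ by \eqref{modes}, using $\partial_\tau^2u_k=f_k-(m-2)\partial_\tau u_k+kk^*u_k$. The kernels have modulus $e^{-k|\re(\tau-\sigma)|}$ or $e^{-k^*|\re(\tau-\sigma)|}$. We have $w^2|d\sigma|\le2w\,d\re\sigma$, and $\rho$ and $\log w$ are $\frac14$-Lipschitz in $\re\tau$. So the integrals in the first two lines of \eqref{modes} gain a factor $C/(1+k)$. In the third line, $|\int_0^\tau w\,d\re\sigma|\le w(\tau)/\theta$. Therefore
\begin{equation}\label{linear}
\|Ju\|_1\le C(\|b\|+\|f\|_2),
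\end{equation}
with $C$ independent of $L$ and of the contour.

Since $|e^{2(\tau-L)}|\le w^2$, the right side of \eqref{neck} is a contraction in $f$ on a small ball of $\|\cdot\|_2$. The fixed point is holomorphic in $(b,\kappa)$. The same argument with $\rho=0$ gives the uniqueness in (1). The factor $e^{k\rho}$ and the equation bound all derivatives on the collars. The integrands in (3) are at most $Cw^2$, so the integrals are bounded.

\textbf{Step 2: Proof of (2).} Let $L$ be real and differentiate \eqref{modes} at fixed $\tau-L$. The result has the same form, with $\dot b_k^+=0$ for $k\ge1$. The other new data are bounded, with the loss of one derivative, so we replace $(1+k)^m$ by $(1+k)^{m-1}$ in the norms. Put $\tilde w=e^{-\theta\min(\tau+L,L)}$. The proof of \eqref{linear} applies with the weight $\tilde w$ for $J\dot u$ and $w\tilde w$ for $\dot f$. By \eqref{neck}, the norm of $\dot f$ is at most $C\eps_0$ times that of $J\dot u$. Applying this to the Picard iterates gives $|\dot u|\le C\tilde w$.

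\textbf{Step 3: Holomorphy in $L$.} Let $\gamma_0$ be the contour which rises by $\im L$ over each of $[-2,-1]$ and $[1,2]$ and is horizontal elsewhere. It satisfies \eqref{slope} for $L\in\Omega_K$, if $K$ is large. Let $\nu(L)$ denote the quantities in (3).

If $b$ has finitely many modes, each Taylor coefficient of $f$ in $(b,\kappa)$ arises from exponentials by finitely many products and integrations. So it is entire in $(\tau,L)$ and independent of the contour. By the uniform bounds and density, $\nu$ is independent of the contour and holomorphic on $\Omega_K$.

\textbf{Step 4: Monodromy.} Fix $N$, let $L$ tend to infinity in a horizontal half-strip, and put $P=2\pi i/\theta$. For $\epsilon\in\{0,1\}^N$, let $\gamma_\epsilon$ be $\gamma_0$ with an extra rise $\epsilon_jP$ over each of the two intervals $j+1\le|\re\tau|\le j+2$, $1\le j\le N$. It joins $\mp(L+P\sum\epsilon_j)$.

All exponentials in \eqref{neck} and \eqref{modes} are $P$-periodic, so we may work on $\C/P\mathbb Z$. There $\gamma_\epsilon=\gamma_0+\sum\epsilon_jc_j$ as chains, where the cycle $c_j$ lies over the $j$-th pair of intervals. This chain makes sense for $\epsilon\in\C^N$. So does the fixed point problem: $f$ is a function on the union of the contours, and each integral is taken over the part of the chain where $\re\sigma$ lies between the real parts of its limits.

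The total variation of the chain satisfies \eqref{slope} as long as $|\epsilon_j|\le\delta_Ne^{\theta\re L}$, for some $\delta_N>0$. Step 1 therefore gives a bounded holomorphic function $\tilde\nu(\epsilon)$ on this polydisc. By uniqueness, $\tilde\nu(\epsilon)=\nu(L+P\sum\epsilon_j)$ on $\{0,1\}^N$. Cauchy's estimate gives
\[\mathsf D^N\nu(L)=\int_{[0,1]^N}\partial_{\epsilon_1}\cdots\partial_{\epsilon_N}\tilde\nu\,d\epsilon=O(e^{-N\theta\re L}).\]
Now (3) follows from Lemma \ref{dulac}(2).
\end{proof}

\section{Detecting Einstein metrics near a tree}
\begin{theorem}\label{loj}
Let $g_i$ converge to a tree with root $g_o$, and let $0\le\sigma_i\to0$. Assume that $\Ric(g_i)=\lambda_ig_i$ away from the end, with $|\lambda_i-\mu|\le\sigma_i$, and that $\Ric(g_i)=O(\sigma_ir^{-\beta-2})$ on the end, if there is one.
\begin{itemize}
\item[(1)] For every $\eps>0$ we have $|\cE(g_i)-\cE(g_o)|\le\eps\sigma_i$ for all large $i$.
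\item[(2)] If the root is compact and $\sigma_i=0$, then a subsequence lies in one path component of the moduli space of Einstein metrics. This component contains a path converging to the root.
\end{itemize}
\end{theorem}

\subsection{The finite-dimensional family}
Dominated convergence gives $\cE(g_i)\to\cE(g_o)$. Fix $s=2m+10$ and a small $r_0$. Apply Proposition \ref{gauge} with a larger index, and replace $g_i$ by $\phi_{i*}g_i$. This changes $g_i$ by $o(1)$ in $H^s_w$ and does not change $\cE(g_i)$.

Let $N_a'$ be $N_a$ without its singular points and the regions $\{d>4\}$. Consider the Hilbert space of triples $\xi=((h_a),(b_e),\lambda)$, where $h_a\in H^s_w(N'_a)$ is a symmetric $2$-tensor, $b_e$ are neck data and $\lambda\in\R$. For an edge $e$ with parent $a$ put $u_e=u(L_e;b_e,-2\lambda\ell_a^2r_0^2)$. Define a metric $g(L,\xi)$ on $M_L$ by $\ell_a^2(g_E+u_e)$ where $d\ge3$, by $\ell_a^2(g_a+h_a)$ on the part of $N_a'$ outside $\{d>2\}$, and by a fixed interpolation in between.

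Let $\cG(L,\xi)$ have the following components, each in its natural Sobolev space:
\begin{itemize}
\item[(i)] $\Ric(g_a+h_a)-\mu\ell_a^2(g_a+h_a)$;
\item[(ii)] $B(g_a+h_a)$ modulo $\cK_a$;
\item[(iii)] $g_a+h_a-g_E-u_e$ on each collar $\{1\le d\le4\}$ of $N_a'$;
\item[(iv)] the differences between the data $b_e$, except $b_0^+$, and the corresponding data of $g_a+h_a-g_E$ on the spheres $\{d=0\}$;
\item[(v)] $\lambda-\mu$.
\end{itemize}
By Proposition \ref{neckprop}(1), $g_i=g(L^i,\xi_i)$ with $\|\cG(L^i,\xi_i)\|\le C\sigma_i$. The $\xi_i$ converge to a point $\xi_\infty$. Indeed $h_a\to0$, so the data in (iv) converge, and $b_0^+\to0$ because $u=o(w)$ at the middle of each neck.

Write $\cE(L,\xi)=\cE(g(L,\xi))$ and
\[\cR(L,\xi)=\int(1+r_L^2)\,|\Ric(g)-\mu g|^2\,d\Vol_g,\qquad g=g(L,\xi).\]
Let $\nu_e(L_e)$ consist of $e^{-2L_e}$ and the quantities in Proposition \ref{neckprop}(3). Since $m\ge4$, the scales $\ell_a$ enter $\cG$, $\cE$ and $\cR$ polynomially, and the neck integrals in $\cE$ and $\cR$ are of the type listed there. Evaluation of a bounded holomorphic map at a point is analytic in the map and the point. Hence $\cG$, $\cE$ and $\cR$ are analytic functions of $((\nu_e(L_e))_e,\xi)$. By continuity, $\cG=0$ at $(\infty,\xi_\infty)$.

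\begin{lemma}\label{fredholm}
The differential $\cG'=d_\xi\cG$ at $(\infty,\xi_\infty)$ has finite-dimensional kernel and closed range.
\end{lemma}
\begin{proof}
It suffices to bound $\|\dot\xi\|$ by $C\|\cG'\dot\xi\|$ plus a compact seminorm. As in \eqref{deturck}, (i) and (ii) control an operator of Laplace type applied to $\dot h_a$. Interior estimates, and the weighted estimate on the end for $0<\beta'<m-2$, bound $\dot h_a$ outside $\{d>2\}$ up to a compact term. Then (iv) bounds $\dot b_e$, up to the finite-dimensional part $\dot b_0^+$. Finally (iii) and (v) bound $\dot h_a$ on the collars.
\end{proof}

\begin{lemma}\label{gradient}
For large real $L$ and $\xi,\xi'$ near $\xi_\infty$,
\begin{gather}
\cR(L,\xi)^{1/2}\le C\cR(L,\xi')^{1/2}+C\|\xi-\xi'\|,\label{lip}\\
|d\cE|\le C\cR^{1/2}\Big(\|d\xi\|+\sum_ee^{-\theta L_e}|dL_e|\Big).\label{grad}
\end{gather}
\end{lemma}
\begin{proof}
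By Proposition \ref{neckprop}(1), the tensors $\Ric-\mu g$ differ on a neck by at most $Cr_L^{-2}w\|\xi-\xi'\|$. The integral of $r_L^{-4}w^2$ over the neck is bounded, as $m\ge4$. On $N_a'$ we use the $H^s_w$ norm and $2\beta'>m-2$. This gives \eqref{lip}.

By \eqref{variation}, $|d\cE(\dot g)|\le C\cR^{1/2}\|(1+r_L)^{-1}\dot g\|_{L^2}$. For a variation of $\xi$ the last norm is at most $C\|\dot\xi\|$. When $L_e$ varies, identify the manifolds $M_L$ by fixing $x$ on $\{\tau\ge1\}$, fixing $x'$ on $\{\tau\le0\}$, and interpolating. By Proposition \ref{neckprop}(2), $|\dot g|\le Ce^{-\theta L_e}$ on $\{\tau\ge1\}$. On the region enclosed by $\{\tau=1\}$, which has volume $O(e^{-mL_e})$, we have $|\dot g|\le C$. Elsewhere $\dot g=0$. This gives \eqref{grad}.
\end{proof}

\subsection{Proofs of Theorems \ref{loj} and \ref{finite}}
\begin{proof}[Proof of Theorem \ref{loj}]
Let $\Pi$ be the orthogonal projection onto the range of $\cG'$, and let $v$ be the component of $\xi-\xi_\infty$ in $\ker\cG'$. By Lemma \ref{fredholm} and the analytic implicit function theorem, $\Pi\cG=0$ has a unique nearby solution $\xi(L,v)$, analytic in $((\nu_e(L_e))_e,v)$. So
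\[F(L,v)=\cE(L,\xi(L,v))-\cE(g_o),\qquad R(L,v)=\cR(L,\xi(L,v))\]
are admissible. Let $v_i$ be the kernel component of $\xi_i-\xi_\infty$, and put $x_i=(L^i,v_i)$. Then $\|\xi_i-\xi(x_i)\|\le C\sigma_i$. Since $\cR(L^i,\xi_i)\le C\sigma_i^2$, Lemma \ref{gradient} gives
\[R(x_i)\le C\sigma_i^2,\qquad F(x_i)=\cE(g_i)-\cE(g_o)+O(\sigma_i^2).\]
In particular $F$ tends to $0$ at $(\infty,0)$.

If (1) fails, then $F(x_i)\ne0$ and $R(x_i)\le CF(x_i)^2$ along a subsequence. Theorem \ref{select} gives a path on which $F\ne0$ and $R\le CF^2$. By \eqref{grad} and Lemma \ref{dulac}(1), for some $\eta>0$,
\[\big|d\log|F|\big|\le C\Big(|dv|+\sum_ee^{-\eta L_e}|dL_e|\Big)\]
on this path. The right side is integrable, which contradicts $F\to0$.

In case (2) we have $\xi_i=\xi(x_i)$ and $R(x_i)=0$. Every real zero of $R$ gives an Einstein metric with constant $\mu$. It is smooth in harmonic coordinates and depends continuously on the zero. So Theorem \ref{select}(2),(3) gives a path of Einstein metrics which is connected to a subsequence of the $g_i$. Along it $L\to\infty$ and $\xi\to\xi_\infty$. By Proposition \ref{neckprop}(1),(2) it has the same Gromov--Hausdorff limit as the $g_i$.
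\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Take any sequence in $\M$, and pass to a subsequence converging to a tree, possibly without edges. If $\mu\ne0$, first rescale by factors tending to $1$ so that $\mu_i=\mu$. Theorem \ref{loj}(1) with $\sigma_i=0$ gives $2\mu\Vol(g_i)=2\mu\Vol(g_0)$ for large $i$. If $\mu=0$, it gives $m|\mu_i|\Vol(g_i)\le\eps|\mu_i|$, so $\mu_i=0$ for large $i$. In both cases Theorem \ref{loj}(2) applies.

Thus every sequence in $\M$ has a subsequence which lies in one path component, whose limit is reached by a path, and on which $\mu\Vol^{2/m}$ equals its value at the limit. Both assertions follow. For the last statement, Myers' theorem and \cite{CN} supply $D$ and $E$.
\end{proof}

\section{Closing off the outermost neck}
We return to the setting of Theorem \ref{main}. Rescale to $\hat g_i=t_i^{-2}g_i$, so that the neck at $p$ is $\{1\le r\le R\}$ with $R=r_0/t_i$. This fixes the scale of $g_b$, which does not affect \eqref{obs} or \eqref{obs2}. Put $w=r^{-\theta}+(r/R)^\theta$. Given a small $\eps$, we choose $r_0$ so that $\hat g_i=g_E+u$ with $u=O(\eps w)$, in harmonic coordinates on a slightly larger annulus, and so that $\kappa=-2\mu_ir_0^2$ satisfies $|\kappa|\le\eps$.

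Since $0<\beta<m-2$, contraction gives a solution $\bar u=O(\eps r^{-\beta})$ of
\[r^2\Delta\bar u=Q(J\bar u)\ \text{ on }\{r\ge1\},\qquad \bar u=u\ \text{ on }\{r=1\}.\]
It depends smoothly on its boundary value in $C^{2,\alpha}$. The difference $\psi=u-\bar u$ vanishes on $\{r=1\}$ and satisfies
\begin{equation}\label{psi}
r^2\Delta\psi=\mathcal Q\cdot J\psi+\kappa(r/R)^2(g_E+u),\qquad \mathcal Q=O(\eps w).
\end{equation}
For $l=0,1$, let $\alpha_l$ be the part of degree $l$ of $\partial_r\psi$ on $\{r=1\}$. We will remove these modes by a change of coordinates, so that $\psi$ has size $t_i^2$.

\begin{lemma}\label{growth}
Let $j\in\{0,1,2\}$ and $4\le R'\le R$, and suppose that $\alpha_l=0$ for $l<j$. Then the norm $A$ of $\psi$ in $r^jC^{2,\alpha}(\{1\le r\le R'\})$ is at most $CA'$, where $A'=\eps w(R')R'^{-j}$.
\end{lemma}
\begin{proof}
By \eqref{psi} and Lemma \ref{right},
\begin{equation}\label{split}
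\psi=\frac\kappa{2m}(r/R)^2g_E+\psi'+\psi'',
\end{equation}
where $\psi'$ has norm at most $C(\eps A+A')$ in $r^jwC^{2,\alpha}$, and $\psi''$ is harmonic. The first term is $O(A'r^j)$. So the values of $\psi''$ on both boundary spheres are bounded by $C(\eps A+A')r^j$, and so are the modes of degree $<j$ of $\partial_r\psi''$ on $\{r=1\}$. Recover the modes of degree $<j$ from their Cauchy data at $r=1$, and the other modes from their Dirichlet data. This bounds $\psi''$ by $C(\eps A+A')$ in $r^jC^{2,\alpha}$. Hence $A\le C(\eps A+A')$, and we take $\eps$ small.
\end{proof}

\begin{proposition}\label{quadratic}
The harmonic coordinates can be changed, without changing their two limits to first order, so that
\[t_i^{-2}\psi=H_i+O(r^2w),\]
where the $H_i$ are bounded tensors with homogeneous quadratic coefficients.
\end{proposition}
\begin{proof}
Let $q=q_1+q_2$, where $q_1$ is an equivariant symmetric linear vector field and $q_2$ is an equivariant homogeneous quadratic one. The constant vector $\Delta q_2$ is $\Gamma$-invariant, so it is zero. By Lemma \ref{right} there is $Y=q_2+O(\eps|q_2|r^2w)$, linear in $q_2$, with $\hat g_i$-harmonic components.

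For small $q$, the functions $x+q_1+Y$ are harmonic coordinates near $\{r=1\}$, and they define new values $\alpha(q)=(\alpha_0,\alpha_1)$. The derivative of $\alpha$ is $O(\eps+|q|)$-close to its value for the flat metric. For the flat metric the linearization is
\[\alpha_l=-(2l+m-2)\,\Lie_{q_{l+1}}g_E\big|_{r=1}.\]
This is an isomorphism, because each symmetric tensor with linear coefficients is $\Lie_{q_2}g_E$ for a unique quadratic $q_2$. If $|q_1|\le C\eps R^{-\theta/2}$ and $|q_2|\le C\eps/R$, the new coordinates are valid on the whole neck and still have $u=O(\eps w)$. Their limits are unchanged to first order.

Lemma \ref{growth} with $j=0$ and $R'=R^{1/2}$ gives $|\alpha_0|\le C\eps R^{-\theta/2}$. By the inverse function theorem, a permitted change with $q_2=0$ achieves $\alpha_0=0$. Now the lemma with $j=1$ and $R'=R$ gives $|\alpha_1|\le C\eps/R$. A second change, with $|q|\le C\eps/R$, achieves $\alpha_0=\alpha_1=0$.

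The lemma with $j=2$ then gives $\psi=O(t_i^2r^2)$. In \eqref{split} we have $\psi'=O(t_i^2r^2w)$. By separation of variables, $t_i^{-2}\psi''$ is a homogeneous quadratic plus $O(r+r^3/R)$.
\end{proof}

Pass to a subsequence with $H_i\to H$ and $t_i^{-2}\psi\to h$ locally smoothly on $\{r>1\}$. At the scale of the bubble we get $h=H+O(r^{2-\theta})$. At the scale of the orbifold, where $y=t_ix$, we get $g_0=g_E+H(y)+O(|y|^{2+\theta})$. So the linearized curvature of $H$ is the curvature of $g_0$ at $p$, and
\begin{equation}\label{H}
H_{ij}=-\tfrac13R_{ikjl}(0)x^kx^l+(\Lie_Zg_E)_{ij}
\end{equation}
for a cubic vector field $Z$.

Let $\chi$ be a cutoff which vanishes outside $\{r>2\}$ and equals $1$ on $\{r\ge3\}$. Put $\tilde g_i=\hat g_i-\chi\psi$ on the part of $M_i$ enclosed by $\{r=4\}$, and continue it by $g_E+\bar u$ to all $r\ge4$.

\begin{proposition}\label{closed}
The metrics $\tilde g_i$ converge to the subtree with ALE root $(N,g_b)$, and they satisfy the hypotheses of Theorem \ref{loj} with $\sigma_i=Ct_i^2$.
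\end{proposition}
\begin{proof}
We have $\Ric(\hat g_i)=t_i^2\mu_i\hat g_i$ and $\psi=O(t_i^2r^2)$. So only the Ricci tensor of $\bar g=g_E+\bar u$ on $\{r\ge3\}$ needs an argument. By \eqref{deturck}, $\Ric(\bar g)=\frac12\Lie_B\bar g$, where $B=B(\bar g)=O(r^{-\beta-1})$. The Bianchi identity gives $\nabla^*\nabla B=\Ric(B)$, a small perturbation of $\Delta B=0$. Near $\{r=2\}$ we have $B=O(t_i^2)$, because $B(\hat g_i)=0$.

Equivariant vector fields have zero spherical means. For them the exterior Dirichlet problem is invertible with weight $r^{-\beta-1}$, since $\beta+1<m-1$. Hence $B=O(t_i^2r^{-\beta-1})$ and $\Ric(\bar g)=O(t_i^2r^{-\beta-2})$.
\end{proof}

\section{Obstruction for resolution}
\subsection{Proof of Theorem \ref{main}}
\textbf{Step 1: An integral identity.} Let $X=\chi\,r\partial_r$, with flow $\varphi_s$. Then $\cE(e^{-2s}\varphi_s^*g)=e^{-(m-2)s}\cE(g)$, so \eqref{variation} gives
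\[(m-2)\cE(g)=\int\langle G(g),\Lie_Xg-2g\rangle .\]
In particular $\cE(g_b)=0$. By Proposition \ref{closed} and Theorem \ref{loj}, $\cE(\tilde g_i)=o(t_i^2)$.

On the regular part of $N$, the tensors $t_i^{-2}G(\tilde g_i)$ converge to
\[G'=-\tfrac{m-2}2\mu g_b-dG_{g_b}(\chi h).\]
They are uniformly bounded, and they are $O(r^{-\beta-2})$ on the end. The deeper bubbles and necks lie where $X=0$, and their volume is negligible. By dominated convergence,
\begin{equation}\label{pair}
\int_N\langle G',k\rangle=0
\end{equation}
for $k=\Lie_Xg_b-2g_b$. If instead $X=\chi Ax$ with $A$ as in the theorem, then $\cE$ is invariant under the flow of $X$. So \eqref{pair} also holds for $k=\Lie_Xg_b$.

\textbf{Step 2: Optimal coordinates.} The transition from the harmonic coordinates to matched optimal coordinates has second derivatives $O(r^{-\beta-1})$. By equivariance it is $x+O(r^{1-\beta})$. The tensor $G'$ is divergence-free and $O(r^{-\beta-2})$, and $2\beta>m-2$. So \eqref{pair} is unchanged if we define $X$ in optimal coordinates. In these we still have $h=H+O(r^{2-\theta})$, and \eqref{optimal} gives
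\[k=k_\infty+O(r^{-m-1}),\qquad (k_\infty)_{ij}=W'_{ikjl}\frac{x^kx^l}{r^{m+2}} .\]
Here $W'=-mW^\infty$ for the dilation, and $W'=\pm A\cdot W^\infty$ for the rotation. The tensor $k_\infty$ has zero trace and divergence, and $k_\infty(\partial_r,\cdot)=0$.

\textbf{Step 3: The two terms.} Let $N_R=N\setminus\{r>R\}$, where now $R\to\infty$. For the rotation, $\int_{N_R}\mathrm{tr}\,k=0$. For the dilation,
\begin{equation}\label{trace}
\int_{N_R}\mathrm{tr}\,k=2\int_{r=R}\iota_Xd\Vol_{g_b}-2m\Vol_{g_b}(N_R)\longrightarrow-2m\cV .
\end{equation}

The operator $dG_{g_b}$ is formally self-adjoint, and $dG_{g_b}(k)=0$. So Green's formula turns $\int_{N_R}\langle dG_{g_b}(\chi h),k\rangle$ into a boundary integral, whose limit involves only $H$, $k_\infty$ and $g_E$. Apart from the terms coming from the Laplacian, each term contains the trace, the divergence or the radial component of $k_\infty$, and vanishes. The limit is therefore
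\[\frac12\int_{S^{m-1}/\Gamma}\big(\langle H,\partial_rk_\infty\rangle-\langle\partial_rH,k_\infty\rangle\big)=-\frac{m+2}2\int_{S^{m-1}/\Gamma}\langle H,k_\infty\rangle .\]
The term $\Lie_Zg_E$ in \eqref{H} contributes nothing, by integration by parts on an annulus and homogeneity. For the other term we use
\[\int_{S^{m-1}}x^ax^bx^cx^d=\frac{\omega_{m-1}}{m(m+2)}(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})\]
and $R_{ikjl}(0)(W'_{ikjl}+W'_{iljk})=\frac32\langle W(0),W'\rangle$. We obtain
\begin{equation}\label{weyl}
\int_{N_R}\langle dG_{g_b}(\chi h),k\rangle\longrightarrow\frac{\omega_{m-1}}{4m|\Gamma|}\langle W(0),W'\rangle .
\end{equation}

For the dilation, \eqref{pair}, \eqref{trace} and \eqref{weyl} give
\[m(m-2)\mu\cV+\frac{\omega_{m-1}}{4|\Gamma|}\langle W(0),W^\infty\rangle=0,\]
which is \eqref{obs}. For the rotation they give \eqref{obs2}.\qed

\subsection{Discussion of examples}
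\subsubsection{Spherical and hyperbolic orbifolds}
\begin{proof}[Proof of Theorem \ref{constant}]
By Theorem \ref{tree} the singular points are isolated, and the outermost bubble at each of them is not flat. So $\mu\cV\ne0$ by Lemma \ref{negative}, and \eqref{obs} forces $W(0)\ne0$. An orbifold of constant curvature $\pm1$ has $\mu\neq0$ and $W\equiv0$.
\end{proof}

\subsubsection{The Eguchi--Hanson metric}
This example checks the constant in \eqref{obs}. Let $\sigma_1,\sigma_2,\sigma_3$ be the standard coframe of $S^3$, with $\sigma_1$ dual to $Ix$ for a complex structure $I$. In optimal coordinates, the Eguchi--Hanson metric with parameter $a$ has
\[g_b-g_E\sim\frac{a^4}{3r^2}\big(-2\sigma_1^2+\sigma_2^2+\sigma_3^2\big),\qquad \cV=-\frac{\pi^2a^4}{12}.\]
Then \eqref{obs} says that the sectional curvatures of the planes $x\wedge Ix$ at $p$ have mean $\mu/6$. Let $\omega$ be the unit self-dual form of $I$, and $\mathbf R^+$ the self-dual block of the curvature operator at $p$. This mean is $\frac12\langle\mathbf R^+\omega,\omega\rangle+\mu/6$, so \eqref{obs} reads $\langle\mathbf R^+\omega,\omega\rangle=0$. Condition \eqref{obs2} says that $\omega$ is an eigenvector of $\mathbf R^+$. Together they give $\mathbf R^+\omega=0$, which is Biquard's obstruction \cite{Biq}.

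\begin{thebibliography}{99}
\bibitem{And89} M. T. Anderson, Ricci curvature bounds and Einstein metrics on compact manifolds, J. Amer. Math. Soc. 2 (1989).
\bibitem{And10} M. T. Anderson, A survey of Einstein metrics on 4-manifolds, arXiv:0810.4830.
\bibitem{AC} M. T. Anderson and J. Cheeger, Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded, Geom. Funct. Anal. 1 (1991).
\bibitem{Bando} S. Bando, Bubbling out of Einstein manifolds, with Correction and addition, Tohoku Math. J. 42 (1990).
\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, Invent. Math. 97 (1989).
\bibitem{Biq} O. Biquard, D\'esingularisation de m\'etriques d'Einstein I, Invent. Math. 192 (2013).
\bibitem{BH} O. Biquard and H.-J. Hein, The renormalized volume of a 4-dimensional Ricci-flat ALE space, arXiv:1901.03647.
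\bibitem{BR} O. Biquard and Y. Rollin, Smoothing singular constant scalar curvature K\"ahler surfaces and minimal Lagrangians, Adv. Math. 285 (2015).
\bibitem{CN} J. Cheeger and A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015).
\bibitem{DO} A. Deruelle and T. Ozuch, A \L ojasiewicz inequality for ALE metrics, arXiv:2007.09937.
\bibitem{HO} Y. Huang and T. Ozuch, Regularity of Einstein 5-manifolds via 4-dimensional gap theorems, arXiv:2512.21317.
\bibitem{Il} Yu. S. Ilyashenko, Finiteness theorems for limit cycles, Transl. Math. Monogr. 94, Amer. Math. Soc., 1991.
\bibitem{KRS} T. Kaiser, J.-P. Rolin and P. Speissegger, Transition maps at non-resonant hyperbolic singularities are o-minimal, arXiv:math/0612745.
\bibitem{Koiso} N. Koiso, Einstein metrics and complex structures, Invent. Math. 73 (1983).
\bibitem{LM} R. Lockhart and R. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12 (1985).
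\bibitem{MV} P. Morteza and J. Viaclovsky, The Calabi metric and desingularization of Einstein orbifolds, J. Eur. Math. Soc. 22 (2020).
\bibitem{OAI} OpenAI, Path selection and an elliptic inequality on degenerating Ricci-flat trees, preprint, September 2026, github.com/openai/math.
\bibitem{Oz1} T. Ozuch, Noncollapsed degeneration of Einstein 4-manifolds I, Geom. Topol. 26 (2022).
\bibitem{Oz2} T. Ozuch, Noncollapsed degeneration of Einstein 4-manifolds II, Geom. Topol. 26 (2022).
\bibitem{Oz3} T. Ozuch, Integrability of Einstein deformations and desingularizations, arXiv:2105.13193.
\bibitem{RSW} J.-P. Rolin, P. Speissegger and A. J. Wilkie, Quasianalytic Denjoy--Carleman classes and o-minimality, J. Amer. Math. Soc. 16 (2003).
\bibitem{WY} B. Wang and H. Yin, Curvature at the infinity of asymptotically flat Einstein manifold, arXiv:2508.16288.
\bibitem{Yao} Y. Yao, Resolution of compact Einstein orbifolds in general dimensions, arXiv:2603.14929.
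\end{thebibliography}
\end{document}
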